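# Sharp well-posedness of two dimensional half-wave maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal Sobolev regularity for the half-wave maps equation from $\mathbb R^{1+2}$ into $\mathbb S^2$. For $s\ge 5/4$ the equation is locally well-posed in $H^s$, for data of any size and with unconditional uniqueness. For $1/2<s<5/4$ there are arbitrarily small data that admit no $H^s$ solution on any time interval. This range contains the scale-critical exponent $s=1$, so the critical well-posedness theory of wave maps does not extend to planar half-wave maps. The two ingredients are A) a splitting of the diagonalized equation into a scalar and a spinorial part, analogous to that of Gavrus and Oh for Maxwell–Dirac, and B) a concentrating two-soliton solution of a resonant equation that governs thin wave fronts.

## 1. Introduction

Let $\mathbb S^2\subset\mathbb R^3$ be the unit sphere, let $Q=(0,0,1)$, and let $|D|=\sqrt{-\Delta}$. A *half-wave map* is a function $u:I\times\mathbb R^d\to\mathbb S^2$ satisfying

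$$\partial_tu=u\times|D|u. \tag{HWM}$$

This is the Hamiltonian flow of the energy $\|u\|_{\dot H^{1/2}}^2$, and it also conserves $\|u-Q\|_{L^2}$. We take data in
$$H^s_Q=\{f:\mathbb R^d\to\mathbb S^2\ :\ f-Q\in H^s\},\qquad H^\infty_Q=\bigcap_sH^s_Q .$$
A *smooth solution* is one in $C(I;H^\infty_Q)$. A *weak solution* is a map $u\in L^\infty(I;H^{1/2}_Q)$ with $u-Q\in C(I;L^2)$ that satisfies (HWM) in distributions, where $\langle u\times|D|u,\phi\rangle$ means $\langle|D|u,\phi\times u\rangle$.

The equation is invariant under $u\mapsto u(\lambda t,\lambda x)$, so the critical Sobolev space is $\dot H^{d/2}$, as for wave maps. Krieger and Sire [KS] and Kiesenhofer and Krieger [KK] asked whether the critical small data theory of wave maps holds for (HWM) in low dimensions.

We treat $d=2$. The threshold for well-posedness turns out to lie a quarter of a derivative above scaling.

**Theorem 1.1** (Well-posedness for $s\ge5/4$). *Let $d=2$. There is a universal constant $\eta_*>0$ with the following property. Let $s\ge5/4$, $M>0$ and $T=(\eta_*/M)^4$.*

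1. *For every $f\in H^s_Q$ with $\|f\|_{\dot H^{5/4}}<M$, there is a solution $u\in C([-T,T];H^s_Q)$ with $u(0)=f$. It satisfies*
$$\|u\|_{L^\infty\dot H^s}+\|u\|_{L^4\dot B^{s-3/4}_{\infty,2}}\lesssim_s\|f\|_{\dot H^s}. \tag{1.1}$$
2. *On this set of data, the map $f\mapsto u$ is continuous from $H^s_Q$ to $C([-T,T];H^s_Q)$. Moreover, $\|u-u'\|_{L^\infty L^2}\lesssim\|f-f'\|_{L^2}$.*
3. *Two weak solutions in $L^\infty(I;H^{5/4}_Q)$ that agree at one time agree on $I$.*

**Theorem 1.2** (Ill-posedness for $s<5/4$). *Let $d=2$, $1/2<s<5/4$ and $0<\kappa<1$.*

1. *There are $t_*\in(0,\kappa)$ and a smooth solution on $[0,t_*]$ such that*
$$u(0)-Q\in C_c^\infty,\qquad\|u(0)-Q\|_{B^s_{2,1}}<\kappa,\qquad\|u(t_*)\|_{\dot H^s}>\kappa^{-1}.$$
2. *There is $f\in C^\infty(\mathbb R^2;\mathbb S^2)$ with $\|f-Q\|_{B^s_{2,1}}<\kappa$ such that, for every $T>0$, no weak solution with $u(0)=f$ belongs to $L^\infty([0,T];H^s_Q)$.*

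**Remark 1.3.** Recall that $B^s_{2,1}\subset H^s$. The case $s=1$ therefore rules out small data well-posedness, even locally in time, in both the critical Sobolev space and the critical Besov space. The restriction $s>1/2$ in Statement 1 is forced by the conservation laws.

Theorem 1.2 is not a blow-up result for smooth solutions, since the datum in Statement 2 is not in $H^{5/4}_Q$. We do not decide whether data in $H^\infty_Q$ can form singularities.

### 1.1. Previous work

Equation (HWM) was introduced in [ZS, LeS]. For $d=1$ it has a Lax pair [GL1] and explicit multi-solitons [BKL]. Global well-posedness in the energy space is treated by Gérard–Lenzmann [GL2] on the circle and by Tang–Tian [TT] on the line.

In higher dimensions, Krieger–Sire [KS] proved global regularity for small data in $\dot B^{d/2}_{2,1}$ when $d\ge5$. Kiesenhofer–Krieger [KK] reached $d=4$, and Liu [L] obtained the critical Sobolev space for $d\ge5$. Marsden [M] treated $d=3$ for small Besov data with additional angular regularity and weights. These works differentiate (HWM) in time and regard the result as a nonlocal perturbation of the wave maps equation. For uniqueness when $d\ge3$, see [ERS].

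For $d=2$, the classical energy method applies when $s>2$. We know of no earlier well-posedness result below this range, nor of any ill-posedness result for $s\ge1$.

The two closest geometric flows behave differently in the plane. Wave maps are well-posed for all $s>1$ [KlS], and have a small data theory in the critical Besov space [Tat] and the critical Sobolev space [T1]. Schrödinger maps have a small data theory in the critical Sobolev space as well [BIKT].

### 1.2. Main ideas

*Scalar and spinorial parts.* Gavrus and Oh [GO], building on [DFS], diagonalize the Dirac operator and split the Maxwell–Dirac nonlinearity in two. The scalar part is $A_\mu\mathcal R^\mu\psi$, where the $\mathcal R^\mu$ are Riesz transforms. The spinorial part contains a product of eigenprojections of opposite signs, which vanishes with the angle between two frequencies. The spinorial part is perturbative, so only a scalar covariant half-wave operator has to be renormalized.

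Our splitting, for which we borrow their terminology, is analogous, with the roles of position and frequency exchanged. The matrix to be diagonalized is $iu(x)\times$, and the kernel of $|D|$ couples its eigenvectors at two points $x,y$. Eigenvectors of the same sign produce a nonlocal version of $A_\mu\mathcal R^\mu$. Eigenvectors of opposite signs have an overlap that vanishes to second order in the angle between $u(x)$ and $u(y)$.

*Renormalization of the scalar part.* We choose the phases of the eigenvectors by parallel transport from coarse to fine scales. This is a variant of Tao's microlocal and caloric gauges [T1, T2]; see also [BIKT]. All error terms are then controlled by $\|u\|^2_{\dot B^{1/2}_{\infty,2}}$, rather than by $\|\nabla u\|_{L^\infty}$. Control parameters of this balanced type appear in [AIT]. The $L^4L^\infty$ Strichartz estimate costs $3/4$ of a derivative, which gives $s=5/4$. The endpoint is included because the control parameter is a square sum over frequencies.

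*Uniqueness.* The $L^2$ distance between two solutions is governed by the volume of a tetrahedron inscribed in $\mathbb S^2$. This gives a difference estimate that needs no gauge. We then compare an arbitrary $H^{5/4}$ solution with smooth ones on frequency-dependent time intervals, in the spirit of [KoT], and remove the resulting loss by iteration.

*Thin wave fronts.* Consider a front of amplitude $\varepsilon$, thickness $1$ and width $W$. It disperses in time $W^2$, while the nonlinearity acts in time $\varepsilon^{-2}$. Its critical norm is $\varepsilon W^{1/2}$. Thus for $\varepsilon^{-1}\ll W\ll\varepsilon^{-2}$ it is small in $\dot H^1$ but evolves nonlinearly, according to a one dimensional resonant equation. We exhibit a two-soliton solution of that equation whose Sobolev norms grow by an arbitrarily large factor.

Several parts of this construction have precedents. Concentration along a null direction was used for ill-posedness in [LiS], and small dispersion limits in [CCT]. Resonant approximations of the cubic half-wave equation appear in [GG, P], and transient two-soliton growth for that equation in [GLPR]. The gluing that turns norm inflation into non-existence follows the strategy of [BL].

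## 2. Preliminaries

### 2.1. Notation and conventions

From now on $d=2$, and $\|\cdot\|_p$ is the norm of $L^p(\mathbb R^2)$. Homogeneous norms ignore constants. The dot product on $\mathbb C^3$ is bilinear. With
$$\delta_hf(x)=f(x+h)-f(x),\qquad d\nu=(2\pi)^{-1}|h|^{-3}dh,$$
we have
$$|D|f=-\,\mathrm{p.v.}\!\int\delta_hf\,d\nu,\qquad\langle|D|f,g\rangle=\frac12\iint\delta_hf\cdot\delta_hg\,dx\,d\nu. \tag{2.1}$$
We fix $\zeta_0\in C_c^\infty(B(0,2))$ with $0\le\zeta_0\le1$, radial and equal to $1$ on $B(0,1)$. For $W\ge1$ we write $\Lambda=(D_1^2+W^{-2}D_2^2)^{1/2}$, where $D_j=-i\partial_j$. This operator is conjugate to $|D|$ by a dilation of $x_2$.

### 2.2. Frequency projections and function spaces

Let $P_{\le k}=\zeta_0(2^{-k}D)$, $P_{>k}=1-P_{\le k}$, $P_k=P_{\le k}-P_{\le k-1}$ and $f_k=P_kf$. The operator $\tilde P_k=P_{\le k+1}-P_{\le k-2}$ satisfies $\tilde P_kP_k=P_k$. We abbreviate $\dot B^\alpha=\dot B^\alpha_{\infty,2}$, so that
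$$\|f\|_{\dot B^\alpha}^2=\sum_k2^{2\alpha k}\|f_k\|_\infty^2 .$$
The bound $\|\delta_hf\|_\infty\lesssim\sum_k\min\{1,2^k|h|\}\|f_k\|_\infty$, with the inequalities of Bernstein, Cauchy–Schwarz and Young, gives
$$\|\delta_hf\|_\infty\lesssim|h|^{1/4}\|f\|_{\dot H^{5/4}},\qquad\|\delta_hf\|_\infty\lesssim|h|^{1/2}\|f\|_{\dot B^{1/2}}, \tag{2.2}$$
$$\int\|\delta_hf\|_\infty\|\delta_hg\|_\infty\,d\nu\lesssim_\alpha\|f\|_{\dot B^\alpha}\|g\|_{\dot B^{1-\alpha}}\qquad(0<\alpha<1). \tag{2.3}$$
The dyadic solution norm is
$$\|f\|_{S_k}=\|f\|_{L^\infty L^2}+2^{-3k/4}\|f\|_{L^4L^\infty}.$$
By Minkowski's inequality, the left side of (1.1) is bounded by a constant times $(\sum_k2^{2sk}\|u_k\|_{S_k}^2)^{1/2}$.

### 2.3. Frequency envelopes

We adapt a notion from [T1]. A positive sequence $(c_k)_{k\in\mathbb Z}$ is *$N$-admissible* if
$$2^{-N}\le c_{k+1}/c_k\le2^{-9/8}.$$
For nonconstant $f\in H^s_Q$ with $5/4\le s<N$, an $N$-admissible majorant of $\|f_k\|_2$ is
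$$c_k(f)=\sum_{j\ge k}2^{\frac98(j-k)}\|f_j\|_2+\sum_{j<k}2^{-N(k-j)}\|f_j\|_2 .$$
Young's inequality and the triangle inequality give
$$\|2^{sk}c_k(f)\|_{\ell^2}\simeq_{s,N}\|f\|_{\dot H^s},\qquad|c_k(f)-c_k(f')|\le c_k(f-f'). \tag{2.4}$$

### 2.4. Standard estimates

We use Calderón's commutator estimate [C], which after dilation reads
$$\|[\Lambda,a]f\|_2\lesssim\|\nabla a\|_\infty\|f\|_2\qquad\text{uniformly in }W\ge1. \tag{2.5}$$
It will often be combined with the following consequence of the antisymmetry of $a\times$:
$$2\langle a\times\Lambda v,v\rangle=\langle[a\times,\Lambda]v,v\rangle. \tag{2.6}$$
The truncated Riesz transforms $\psi\mapsto\int_{r'<|h|<r}h_j\psi(\cdot+h)\,d\nu$ are bounded on $L^2$, uniformly in $r'$ and $r$. The Strichartz estimate [KeT] states that
$$\|\tilde P_k\psi\|_{L^4L^\infty}\lesssim2^{3k/4}\big(\|\psi(0)\|_2+\|(i\partial_t+|D|)\psi\|_{L^1L^2}\big). \tag{2.7}$$
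Finally, let $G$ be smooth with $G(0)=0$, and let $\sigma>1$. Then $w\mapsto G(w)$ is continuous on $H^\sigma$, and Moser's estimate
$$\|G(w)\|_{\dot H^\sigma}\le C(\|w\|_\infty)\|w\|_{\dot H^\sigma}$$
holds. The homogeneous version follows from the usual one [Tay] by scaling.

### 2.5. Small parameters and regularization

We use universal constants $0<\eta_*\ll\eta_0\ll1$. If $f\in H^{5/4}_Q$, $\|f\|_{\dot H^{5/4}}\le\eta_0$ and $k\ge0$, then $\|P_{>k}f\|_\infty\le1/2$. Hence
$$f^{[k]}=P_{\le k}f/|P_{\le k}f|$$
belongs to $H^\infty_Q$, and $|f^{[k]}-f|\le2|P_{>k}f|$. Together with Moser's estimate, this gives, for $\sigma\ge5/4$,
$$\|f^{[k]}-f\|_2\lesssim2^{-5k/4},\qquad\|f^{[k]}\|_{\dot H^\sigma}\lesssim_\sigma2^{(\sigma-5/4)k}\|f\|_{\dot H^{5/4}}. \tag{2.8}$$
If also $f\in H^s_Q$ with $s\ge 5/4$, then $f^{[k]}\to f$ in $H^s_Q$.

## 3. Decomposition of the nonlinearity

### 3.1. Diagonalization

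A *frame* at $p\in\mathbb S^2$ is a vector $e=e_1+ie_2$ such that $(e_1,e_2,p)$ is a positively oriented orthonormal basis. It is unique up to a phase. The Hermitian matrix $ip\times$ has eigenvectors $e,\bar e,p$, with eigenvalues $1,-1,0$. For $a,b\in\mathbb R^3$,
$$a=\tfrac12(e\cdot a)\bar e+\tfrac12(\bar e\cdot a)e+(p\cdot a)p, \tag{3.1}$$
$$e\cdot(a\times b)=i\big[(p\cdot a)(e\cdot b)-(e\cdot a)(p\cdot b)\big]. \tag{3.2}$$
A smooth frame $e$ along a map $u$ has a real connection form $A_\alpha=\frac1{2i}\bar e\cdot\partial_\alpha e$. Differentiating the orthogonality relations gives
$$\partial_\alpha e=iA_\alpha e-(e\cdot\partial_\alpha u)u,\qquad\partial_\alpha A_\beta-\partial_\beta A_\alpha=u\cdot(\partial_\alpha u\times\partial_\beta u). \tag{3.3}$$
Multiplying $e$ by $\exp(i\chi)$ replaces $A$ by $A+d\chi$.

### 3.2. The scalar and spinorial parts

Let $u$ be a smooth solution, and let $e$ be a frame along $u$ with bounded derivatives of all orders. Set
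$$\psi_k=e\cdot u_k,\qquad n_k=u\cdot u_k,$$
so that $|u_k|^2=|\psi_k|^2+n_k^2$. In $\psi_k$ and $n_k$ the subscript is only a label. Define
$$\mathcal N^R\psi(x)=\mathrm{p.v.}\!\int\big(\tfrac12e(x)\cdot\bar e(x+h)-1\big)\psi(x+h)\,d\nu,$$
$$\mathcal N^S\psi(x)=\int\tfrac12e(x)\cdot e(x+h)\,\overline{\psi(x+h)}\,d\nu,$$
$$\mathcal T_k=ie\cdot\big(P_k(u\times|D|u)-u\times|D|u_k\big)+\int(e\cdot\delta_hu)\,\delta_hn_k\,d\nu .$$

**Lemma 3.1.** *We have*
$$(i\partial_t+|D|)\psi_k=-A_t\psi_k+\mathcal N^R\psi_k+\mathcal N^S\psi_k+\mathcal T_k. \tag{3.4}$$

*Proof.* The field $v=u_k-n_ku$ is orthogonal to $u$, and $e\cdot v=\psi_k$. Expanding $v(x+h)$ by (3.1) inside (2.1), we obtain
$$e\cdot|D|v=|D|\psi_k-\mathcal N^R\psi_k-\mathcal N^S\psi_k .$$
By (3.3), $e\cdot\partial_tv=(\partial_t-iA_t)\psi_k$. By (3.2), $e\cdot(u\times b)=ie\cdot b$. Hence (3.4) holds with $ie\cdot(\partial_tv-u\times|D|v)$ in place of $\mathcal T_k$.

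The summand $u_k$ of $v$ contributes the first term of $\mathcal T_k$. Since $e\cdot\partial_tu=ie\cdot|D|u$, the summand $-n_ku$ contributes
$$n_k\,e\cdot|D|u-e\cdot|D|(n_ku)=\int(e\cdot\delta_hu)\,\delta_hn_k\,d\nu.\qquad\square$$

We call $-A_t+\mathcal N^R$ the *scalar part* and $\mathcal N^S$ the *spinorial part*.

**Remark 3.2** (Parallelism with Maxwell–Dirac). By (3.3),
$$\tfrac12e(x)\cdot\bar e(x+h)-1=-iA_jh^j+O(|h|^2).$$
So the leading term of $\mathcal N^R$ is $A_j\mathcal R^j$, with $\mathcal R_j=D_j/|D|$. Up to sign conventions, this is the term appearing in the covariant half-wave operator of [GO].

### 3.3. The resonant equation

If $u(t,x_1,x_2/W)$ is to solve (HWM), then $u$ must solve
$$\partial_tu=u\times\Lambda u. \tag{3.5}$$
Write $u=(z,u^3)\in\mathbb C\times\mathbb R$. The first component of (3.5) is
$$\partial_tz=i\Lambda z+i\big((u^3-1)\Lambda z-z\Lambda u^3\big). \tag{3.6}$$
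Let $\mathcal P_\pm$ be the projections to frequencies $\pm\xi_1>0$, so that $i|D_1|=\partial_1(2\mathcal P_+-1)$. If $\phi=\mathcal P_+\phi$, then
$$\tfrac i2\big(\phi\,|D_1|(|\phi|^2)-|\phi|^2\,|D_1|\phi\big)=\phi\,\partial_1\mathcal P_+|\phi|^2-\tfrac12\partial_1(|\phi|^2\phi). \tag{3.7}$$
This is the cubic part of (3.6) when $W=\infty$. Keeping only its positive frequencies gives the *resonant equation*
$$\partial_\tau\phi=\phi\,\partial_1\mathcal P_+|\phi|^2-\tfrac12\partial_1\mathcal P_+(|\phi|^2\phi),\qquad\phi=\mathcal P_+\phi. \tag{R}$$

## 4. Statement of the main estimates

We collect here the results from which the two theorems will be deduced. At each time, let
$$\mathcal B=\|u\|_{\dot B^{1/2}},\qquad b_k=\sum_{j>k-10}2^{j-k}\|u_j\|_2 .$$

**Proposition 4.1** (Differences). *Let $u,u'$ be weak solutions and let $v=u'-u$.*

1. *If $u,u'\in L^\infty H^1_Q$, then*
$$\Big|\frac d{dt}\|v\|_2^2\Big|\le\frac12\|v\|_2^2\int\|\delta_hu\|_\infty\|\delta_hu'\|_\infty\,d\nu. \tag{4.1}$$
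2. *If $u$ is smooth and $\zeta\in C_c^\infty(\mathbb R^2;\mathbb R)$, then*
$$\Big|\frac d{dt}\|\zeta v\|_2^2\Big|\lesssim\|\nabla u\|_\infty\|\zeta v\|_2^2+\|\nabla\zeta\|_\infty\|v\|_2\|\zeta v\|_2. \tag{4.2}$$

Take $u=Q$ and $\zeta=\zeta_0(\cdot/R)$ in (4.2), and let $R\to\infty$. This shows that every weak solution conserves $\|u'-Q\|_2$.

The spinorial part and the remainder can be estimated in any gauge.

**Proposition 4.2** (Spinorial part and remainder). *For $u\in H^\infty_Q$, any frame along $u$, $k\in\mathbb Z$ and $p\in\{2,\infty\}$,*
$$\|\mathcal N^S\psi\|_2\lesssim\mathcal B^2\|\psi\|_2, \tag{4.3}$$
$$\|\mathcal T_k\|_2\lesssim\mathcal B^2b_k, \tag{4.4}$$
$$\|n_k\|_p\lesssim2^{-k/4}\|u\|_{\dot H^{5/4}}\sum_{j>k-10}\|u_j\|_p, \tag{4.5}$$
$$\|P_k(u\times|D|u)\|_2\lesssim2^kb_k. \tag{4.6}$$

The scalar part requires a choice of gauge.

**Proposition 4.3** (Scalar part). *Let $u$ be a smooth solution on $[0,T]$, with $T\le1$ and $\|u\|_{L^\infty\dot H^{5/4}}\le\eta_0$. There is a frame along $u$, with bounded derivatives of all orders, such that at each time*
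$$\|\delta_he\|_\infty\lesssim|h|^{1/4},\qquad\|A_t\|_\infty\lesssim\mathcal B^2,\qquad\|\mathcal N^R\psi\|_2\lesssim(1+\mathcal B^2)\|\psi\|_2. \tag{4.7}$$

The last two propositions concern ill-posedness.

**Proposition 4.4** (Concentrating two-soliton). *Let $1/2<s<3/2$ and $0<\mu\le1$. Equation (R) has a solution $\phi\in C^\infty(\mathbb R;H^\infty(\mathbb R))$ such that, with constants independent of $\mu$,*
$$\|\phi(-2\mu^{-1/2})\|_{H^2}\lesssim1,\qquad\|\phi(0)\|_{\dot H^s}\gtrsim_s\mu^{1/2-s}.$$

**Proposition 4.5** (Resonant approximation). *Let $\Phi\in C^\infty([0,\tau_*];H^\infty(\mathbb R^2))$ solve (R), with $x_2$ as a parameter. Let $W=W(\varepsilon)$ satisfy $\varepsilon W\to\infty$ as $\varepsilon\to0$. For small $\varepsilon$, equation (3.5) has a smooth solution $u^\varepsilon$ on $[0,\tau_*\varepsilon^{-2}]$ with $u^\varepsilon(0)-Q\in C_c^\infty$ and*
$$\sup_t\big\|u^\varepsilon(t)-Q-\varepsilon\big(\Phi(\varepsilon^2t,x_1+t,x_2),0\big)\big\|_{H^3}=o(\varepsilon).$$

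Propositions 4.1, 4.2 and 4.3 are proved in Sections 6, 7 and 8 respectively. Propositions 4.4 and 4.5 are proved in Section 9.

## 5. Proof of the main theorems

### 5.1. Smooth solutions

**Lemma 5.1.** *Every datum in $H^\infty_Q$ launches a unique smooth solution of (3.5), which continues as long as $w=u-Q$ is bounded in $H^3$. For integers $m\ge3$, uniformly in $W\ge1$,*
$$\Big|\frac d{dt}\|w\|_{H^m}^2\Big|\lesssim_m\|w\|_{H^3}^2\|w\|_{H^m}^2. \tag{5.1}$$

*Proof.* Apply $\partial^\alpha$ to (3.5), with $|\alpha|\le m$, and pair with $\partial^\alpha w$. The term in which every derivative falls on $\Lambda w$ is estimated by (2.5) and (2.6). The other terms contain products of derivatives of $\nabla w^i$ and $\Lambda w^j$ of total order at most $m-1$, and Moser's product estimate applies to them. Each term of a triple product contains each of the three components once. Therefore
$$\Big|\frac d{dt}\|w\|_{H^m}^2\Big|\lesssim\sum_{\{i,j,l\}=\{1,2,3\}}\|w^i\|_{H^3}\|w^j\|_{H^m}\|w^l\|_{H^m}. \tag{5.2}$$

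This computation does not use $|u|=1$. It holds uniformly in $n$ for the regularized equations $\partial_tu=J(Ju\times\Lambda Ju)$, where $J=P_{\le n}$. Existence and continuation follow by compactness, as for symmetric hyperbolic systems [Tay]. The limit satisfies $\partial_t|u|^2=0$, and uniqueness follows from (4.1).

Finally, $|u|=1$ implies $w^3=-\frac12|w|^2$. Hence $\|w^3\|_{H^m}\lesssim\|w\|_\infty\|w\|_{H^m}$, and (5.2) gives (5.1). $\square$

### 5.2. Main a priori estimate

**Proposition 5.2.** *Let $u$ be a smooth solution on $[0,T]$, $T\le1$, with*
$$\|u\|_{L^\infty\dot H^{5/4}}\le\eta_0,\qquad\|\mathcal B\|_{L^2[0,T]}\le1. \tag{5.3}$$
*If $c$ is $N$-admissible and $\|u_k(0)\|_2\le c_k$ for all $k$, then $\|u_k\|_{S_k}\lesssim_Nc_k$ for all $k$.*

*Proof.* Since $u$ is smooth, the quantities
$$X(t)=\sup_k\frac{\|u_k(t)\|_2}{c_k},\qquad Y=\sup_k\frac{\|u_k\|_{L^4L^\infty}}{2^{3k/4}c_k}$$
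are bounded. Admissibility gives $b_k\lesssim_NXc_k$.

**Step 1: The diagonalized equation.** Use the frame from Proposition 4.3. By (3.4), (4.3), (4.4) and (4.7),
$$\|(i\partial_t+|D|)\psi_k\|_2\lesssim_N(1+\mathcal B^2)Xc_k. \tag{5.4}$$

**Step 2: Recovery of $u_k$.** Let $\tilde K_k$ be the kernel of $\tilde P_k$. Since $u_k=\tilde P_ku_k$,
$$\tilde P_k\psi_k-\psi_k=\int\tilde K_k(h)\,\delta_he\cdot u_k(\cdot+h)\,dh .$$
By (4.7), this has $L^p$ norm $O(2^{-k/4}\|u_k\|_p)$. Together with (4.5), we get
$$\|u_k\|_p\le\|\tilde P_k\psi_k\|_p+C2^{-k/4}\sum_{j>k-10}\|u_j\|_p. \tag{5.5}$$
Choose $k_0=k_0(N)$ so large that, for $k\ge k_0$, the last term is at most $\frac12Xc_k$ when $p=2$, and has $L^4_t$ norm at most $\frac12Y2^{3k/4}c_k$ when $p=\infty$.

**Step 3: Conclusion.** For $k\ge k_0$, use (5.4), (5.5) and the unitarity of $e^{it|D|}$. For $k<k_0$, integrate (4.6) in time. This yields
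$$X(t)\le1+\tfrac12X(t)+C_N\int_0^t(1+\mathcal B^2)X\,dt'.$$
By Grönwall's inequality, $X\lesssim_N1$.

To bound $Y$, use (2.7), (5.4) and (5.5) for $k\ge k_0$, and Bernstein's inequality for $k<k_0$. We obtain $Y\le C_N+\frac12Y$. $\square$

### 5.3. Existence and continuous dependence

We prove Statements 1 and 2 of Theorem 1.1. By scaling we may take $M=\eta_*$ and $T=1$. Composing $u$ with a reflection that fixes $Q$ reverses time, so we work on $[0,1]$.

**Step 1: Smooth data.** Let $f\in H^\infty_Q$. As long as (5.3) holds, Proposition 5.2 with $N=2$ and (2.4) bound both norms in (5.3) by $C\eta_*$. If $\eta_*$ is small, a continuity argument shows that (5.3) holds on every interval $[0,T]\subset[0,1]$ of existence.

Proposition 5.2 with $N=4$ and conservation of $\|u-Q\|_2$ then bound the $H^3$ norm. So the solution exists on $[0,1]$, and for every $N\ge2$,
$$\|u_k\|_{S_k}\lesssim_Nc_k(f). \tag{5.6}$$
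By (4.1), (2.3) and (5.3), any two such solutions satisfy
$$\|u-u'\|_{L^\infty L^2}\lesssim\|f-f'\|_2. \tag{5.7}$$

**Step 2: Rough data.** Fix $N>s$. Suppose that $f^n\to f$ in $H^s_Q$, and that the corresponding solutions $u^n$ obey (5.6) and (5.7). By (2.4), the sequences $(2^{sk}c_k(f^n))_k$ converge in $\ell^2$. Hence
$$\lim_{J\to\infty}\sup_n\|P_{>J}u^n\|_{L^\infty H^s}=0 .$$
With (5.7), this shows that $u^n$ is Cauchy in $C([0,1];H^s_Q)$.

Taking $f^n=f^{[n]}$ produces a solution with datum $f$. The bounds (5.6) and (5.7) pass to the limit, and (5.6) implies (1.1). The same argument, applied to an arbitrary convergent sequence of data, proves continuity.

### 5.4. Unconditional uniqueness

We prove Statement 3 of Theorem 1.1. By (4.1) and (2.3), it is enough to show that every weak solution $u'\in L^\infty H^{5/4}_Q$ lies in $L^2_{\rm loc}\dot B^{1/2}$. After rescaling and restricting in time, we may assume that $|I|\le1$ and that $\|u'(t)\|_{\dot H^{5/4}}\ll\eta_*$ for all $t\in I$.

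Set $G_J=\|P_{\le J}u'\|_{L^2(I;\dot B^{1/2})}$. For $H\ge1$ and $0<a\le1/4$, consider the statement
$$G_J\le H2^{aJ}\quad\text{for all integers }J\ge0. \tag{5.8}$$
By Bernstein's inequality, it holds with $a=1/4$ and some $H$. We claim that (5.8) implies the same statement with $(H,a)$ replaced by $(CH^{1/2},3a/5)$, where $C\ge1$ is universal. Iterating the claim gives $\sup_JG_J\le C^2$, which is what we need.

**Step 1: Subdivision.** Fix $J$, let $k=\lceil6J/5\rceil$, and put
$$\gamma(t)=\|P_{\le k}u'\|_{\dot B^{1/2}}+2^{k/3}\|P_{>k}u'\|_{\dot B^{1/6}} .$$
Since $a\le1/4<1/3$,
$$\|\gamma\|_{L^2(I)}\lesssim G_k+\sum_{j\ge k}2^{-(j-k)/3}G_{j+1}\lesssim H2^{ak}.$$
We may therefore divide $I$ into $O(H^22^{2ak})$ intervals $I'$, on each of which $\|\gamma\|_{L^2(I')}\le1$.

**Step 2: Comparison on one interval.** Choose $t_0\in I'$, and let $u$ be the smooth solution with $u(t_0)=u'(t_0)^{[k]}$. By (2.8) and Section 5.3 it exists on $I'$. Applying (1.1) with $s=5/4$ and $s=19/12$ gives
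$$\|u\|_{L^4\dot B^{1/2}}+2^{-k/3}\|u\|_{L^4\dot B^{5/6}}\lesssim1 .$$
Split $u'=P_{\le k}u'+P_{>k}u'$ and use (2.3) with $\alpha=1/2$ and $\alpha=5/6$. We get
$$\int_{I'}\int\|\delta_hu\|_\infty\|\delta_hu'\|_\infty\,d\nu\,dt\lesssim\|\gamma\|_{L^2(I')}\le1 .$$
Now (4.1) and (2.8) give $\|u'-u\|_{L^\infty(I';L^2)}\lesssim2^{-5k/4}$. By Bernstein's inequality,
$$\|P_{\le J}u'\|_{L^4(I';\dot B^{1/2})}\lesssim1+2^{3J/2-5k/4}\lesssim1 .$$

**Step 3: Summation.** Adding fourth powers over the intervals and using $|I|\le1$, we find
$$G_J\lesssim(H^22^{2ak})^{1/4}\lesssim H^{1/2}2^{3aJ/5}.$$
This proves the claim and completes the proof of Theorem 1.1. $\square$

### 5.5. Norm inflation

We prove Statement 1 of Theorem 1.2. Take $\phi$ from Proposition 4.4, and set
$$\tau_*=2\mu^{-1/2},\qquad a=\mu^{(s-1/2)/2}.$$
Fix a real $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,1]$. Since (R) is cubic,
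$$\Phi(\tau,x)=\chi(x_2)\,\phi\big(\chi(x_2)^2\tau-\tau_*,\,x_1\big)$$
also solves (R). Uniformly in $\mu$,
$$\|\Phi(0)\|_{H^2}\lesssim1,\qquad\||D_1|^s\Phi(\tau_*)\|_2\gtrsim a^{-2}.$$

Let $\lambda=\varepsilon^{-2}\log(1/\varepsilon)$, and define $W$ by $\lambda^{s-1}W^{1/2}\varepsilon=a$. Then
$$\varepsilon W=a^2\varepsilon^{4s-5}\big(\log(1/\varepsilon)\big)^{2-2s}\longrightarrow\infty .$$
This is where we use $s<5/4$. With $u^\varepsilon$ from Proposition 4.5, the map
$$u(t,x)=u^\varepsilon(\lambda t,\lambda x_1,\lambda x_2/W)$$
solves (HWM) up to the time $t_*=\tau_*/\log(1/\varepsilon)$. A change of variables gives
$$\|u(t)-Q\|_{\dot H^\sigma}=\lambda^{\sigma-1}W^{1/2}\|\Lambda^\sigma(u^\varepsilon(\lambda t)-Q)\|_2 .$$
The symbol of $\Lambda$ lies between $|\xi_1|$ and $|\xi|$. So once $\varepsilon$ is small in terms of $\mu$,
$$\|u(0)-Q\|_2\lesssim a\lambda^{-s},\qquad\|u(0)-Q\|_{H^2}\lesssim a\lambda^{2-s},\qquad\|u(t_*)\|_{\dot H^s}\gtrsim a^{-1},$$
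with constants independent of $\mu$. Interpolating the first two bounds gives $\|u(0)-Q\|_{B^s_{2,1}}\lesssim a$. It remains to choose $\mu$, and then $\varepsilon$, sufficiently small.

### 5.6. Non-existence

We prove Statement 2 of Theorem 1.2. By Statement 1, for each $n\ge1$ there is a smooth solution $u^n$ on $[0,t_n]$, with $t_n<1/n$, such that
$$u^n(0)-Q\in C_c^\infty,\qquad\|u^n(0)-Q\|_{B^s_{2,1}}<2^{-n}\kappa,\qquad\|u^n(t_n)-Q\|_{H^s}>n+1 .$$
Choose $g^n\in C_c^\infty$ with $\|g^n\|_{H^{-s}}=1$ and $\langle u^n(t_n)-Q,g^n\rangle>n+1$.

Let $R_n\ge1$ be large radii, fixed below, such that $u^n(0)-Q$ and $g^n$ are supported in $B(0,R_n)$. Choose points $x_n$ so that the balls $B(x_n,2R_n)$ are disjoint, and put
$$f=Q+\sum_n\big(u^n(0,\cdot-x_n)-Q\big).$$
Then $f$ is a $C^\infty$ map into $\mathbb S^2$, and $\|f-Q\|_{B^s_{2,1}}<\kappa$.

Let $u'$ be a weak solution on $[0,T]$ with datum $f$, and take $n$ with $t_n\le T$. Apply (4.2) with
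$$v=u'-u^n(\cdot,\cdot-x_n),\qquad\zeta=\zeta_0\big((\cdot-x_n)/R_n\big).$$
We have $\zeta v(0)=0$, and $\|v\|_2\lesssim1$ by conservation. Hence
$$\|\zeta v(t_n)\|_2\le C_n/R_n,$$
where $C_n$ depends only on $u^n$. We can therefore fix $R_n\ge C_n\|g^n\|_2$ in advance, independently of $u'$.

Testing against $g^n(\cdot-x_n)$ gives $\|u'(t_n)-Q\|_{H^s}>n$ for all large $n$. Since $u'-Q$ is continuous in $L^2$, an $L^\infty H^s$ bound would hold at every time. Thus $u'\notin L^\infty([0,T];H^s_Q)$. $\square$

## 6. Interlude: null structure on the sphere

The first lemma is our counterpart of the spinorial null structure of [DFS, GO].

**Lemma 6.1.** *If $e,e'$ are frames at $p,p'\in\mathbb S^2$, then $|e\cdot e'|=\frac12|p-p'|^2$.*

*Proof.* Both sides are invariant under rotations and changes of phase. So we may take $p=Q$, $e=(1,i,0)$, $p'=(\sin\alpha,0,\cos\alpha)$ and $e'=(\cos\alpha,i,-\sin\alpha)$. Then both sides equal $1-\cos\alpha$. $\square$

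The second lemma follows from Crelle's classical formula for the circumradius of a tetrahedron. We include a proof.

**Lemma 6.2.** *For $p,q,p',q'\in\mathbb S^2$,*
$$|\det(p'-p,\;q-p,\;q'-p)|\le\tfrac12|p-p'|\,|q-q'|\,|p-q|\,|p'-q'| .$$

*Proof.* Call the three columns $a,b,c$; we may assume they are nonzero. Write $a^*=a/|a|^2$, and similarly for $b$ and $c$. Since $|p+a|=1$, we have $a^*\cdot p=-1/2$. Thus $a^*,b^*,c^*$ lie in a plane at distance $1/2$ from the origin, and
$$|\det(a^*,b^*,c^*)|\le\tfrac12|a^*-c^*|\,|b^*-c^*|=\frac{|a-c|\,|b-c|}{2|a||b||c|^2}.$$
Multiply by $|a|^2|b|^2|c|^2$. $\square$

*Proof of Proposition 4.1.* In Statement 1, $v$ is Lipschitz in time with values in $L^2$, and
$$\partial_tv=u\times|D|v+v\times|D|u'.$$
By (2.1),
$$\frac d{dt}\|v\|_2^2=-2\langle|D|v,u\times v\rangle=-\iint\det(\delta_hv,\delta_hu,v)\,dx\,d\nu .$$
Apply Lemma 6.2 to $p=u(x)$, $q=u(x+h)$, $p'=u'(x)$ and $q'=u'(x+h)$. The determinant is at most
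$$\tfrac12|v(x)|\,|v(x+h)|\,|\delta_hu(x)|\,|\delta_hu'(x)|$$
in absolute value, and (4.1) follows.

For Statement 2, note that $|v|^2=2-2u\cdot u'$ is affine in $u'$. Testing the equation for $u'$ against $\zeta^2u$ therefore gives
$$\frac12\frac d{dt}\|\zeta v\|_2^2=-\langle|D|v,\zeta^2u\times v\rangle=\langle u\times|D|(\zeta v),\zeta v\rangle-\langle[\zeta,|D|]v,u\times\zeta v\rangle .$$
Now use (2.5) and (2.6). $\square$

## 7. Proof of the bilinear and trilinear estimates

We prove Proposition 4.2. Estimate (4.3) follows from Lemma 6.1 and (2.3).

**Step 0: Frequency splitting.** Fix $k$ and write
$$u=\ell+g=\ell'+g',\qquad\ell=P_{\le k-5}u,\quad\ell'=P_{\le k-10}u .$$
Summing over dyadic pieces gives
$$\|\nabla\ell\|_\infty+\||D|\ell\|_\infty\lesssim\min\{2^k,2^{k/2}\mathcal B\},\qquad\|g\|_2+2^{-k}\|\nabla g\|_2\lesssim b_k, \tag{7.1}$$
and the second bound also holds for $g'$. Since $P_k(\ell\times|D|\ell)=0$,
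$$P_k(u\times|D|u)=P_k(g\times|D|\ell+u\times|D|g). \tag{7.2}$$
This proves (4.6).

**Step 1: Bilinear estimates for normal components.** As in [KS], we use the constraint $|u|^2=1$. Let
$$Z\in\{P_k,\ 2^{-k}\partial_jP_k,\ P_{>k-5},\ 2^{-k}|D|P_{>k-5}\}.$$
Each of these operators has the form
$$Zf=\mathrm{p.v.}\!\int K(h)\,\delta_hf\,dh,\qquad|K(h)|\lesssim2^{-k}|h|^{-3}.$$
For the first three, $K$ is a rescaled Schwartz function. For the last, use (2.1) and the fact that the kernel of $|D|P_{\le k-5}$ is integrable, has mean zero, and is $O(|h|^{-3})$.

We have $\int K|\delta_hf|^2dh=Z(|f|^2)-2f\cdot Zf$. Moreover, $Z$ annihilates $|u|^2$, $\ell'$ and $|\ell'|^2$. Subtracting the identities for $f=u$ and $f=\ell'$ gives
$$2u\cdot Zu=-\int K(h)\,\delta_hg'\cdot\delta_h(u+\ell')\,dh. \tag{7.3}$$
For $Z=P_k$, this identity and the first bound in (2.2) prove (4.5).

For general $Z$, use the second bound in (2.2) together with $\|\delta_hg'\|_2\lesssim\min\{1,2^k|h|\}b_k$. Then $\|u\cdot Zu\|_2\lesssim2^{-k/2}\mathcal Bb_k$. Since
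$$\nabla n_k=u\cdot\nabla u_k+\nabla\ell\cdot u_k+\nabla g\cdot u_k$$
and $\|u_k\|_\infty\le2^{-k/2}\mathcal B$, we conclude with (7.1) that
$$\|n_k\|_2+\|u\cdot g\|_2+2^{-k}\big(\|\nabla n_k\|_2+\|u\cdot|D|g\|_2\big)\lesssim2^{-k/2}\mathcal Bb_k. \tag{7.4}$$
Finally, $u\cdot\delta_hu=-\frac12|\delta_hu|^2$. The kernel bound for $|D|P_{\le k-5}$ and (2.3) therefore give
$$\|u\cdot|D|\ell\|_\infty\lesssim\mathcal B^2. \tag{7.5}$$

**Step 2: The second term of $\mathcal T_k$.** By (2.2) and (7.4), its $L^2$ norm is bounded by a constant times
$$2^{-k/2}\mathcal B^2b_k\int|h|^{1/2}\min\{1,2^k|h|\}\,d\nu\lesssim\mathcal B^2b_k .$$

**Step 3: The commutator.** Let $K_k$ be the kernel of $P_k$, and write $y=x+h$. By (7.2) and $P_kg=u_k$,
$$\big(P_k(u\times|D|u)-u\times|D|u_k\big)(x)=\int K_k(h)\big[g(y)\times|D|\ell(y)+\delta_hu(x)\times|D|g(y)\big]dh .$$
From (3.2),
$$|e(x)\cdot(a\times b)|\le|u(y)\cdot a|\,|b|+|a|\,|u(y)\cdot b|+2|\delta_hu(x)|\,|a|\,|b| .$$
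Also $|u(y)\cdot\delta_hu(x)|=\frac12|\delta_hu(x)|^2$. Hence the product of $e(x)$ with the bracket has $L^2_x$ norm at most a constant times
$$\begin{aligned}&\|u\cdot g\|_2\||D|\ell\|_\infty+\|g\|_2\|u\cdot|D|\ell\|_\infty+\|\delta_hu\|_\infty\|g\|_2\||D|\ell\|_\infty\\&\qquad+\|\delta_hu\|_\infty^2\||D|g\|_2+\|\delta_hu\|_\infty\|u\cdot|D|g\|_2 .\end{aligned}$$
By (2.2), (7.1), (7.4) and (7.5), this is $O\big((1+2^k|h|)\mathcal B^2b_k\big)$. Integrating against $|K_k|$ completes the proof of (4.4). $\square$

## 8. Renormalization of the covariant half-wave operator

We prove Proposition 4.3. At each time, define
$$\omega(r)=\sup_{|h|\le r}\|\delta_hu\|_\infty,\qquad m(r)=\sum_k\min\{2^kr,(2^kr)^{-1}\}^{1/4}\,2^{k/2}\|u_k\|_\infty .$$
The bounds of Section 2.2 and Cauchy–Schwarz give
$$\omega(r)\lesssim\min\{\eta_0r^{1/4},\,r^{1/2}m(r)\},\qquad\int_0^\infty m(r)^2\frac{dr}r\lesssim\mathcal B^2. \tag{8.1}$$
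Moreover, $m(r')\le\max\{r/r',r'/r\}^{1/4}m(r)$. Consequently,
$$\int\min\{1,|h|/r\}\,\omega(|h|)\,d\nu\lesssim\min\{r^{-3/4},\,r^{-1/2}m(r)\}. \tag{8.2}$$

**Step 1: A homotopy across scales.** Take $0\le\varphi\in C_c^\infty(B(0,1))$ with integral $1$. For $0\le r\le1$, set
$$V(r,t,x)=\int\varphi(h)\,u(t,x-rh)\,dh,\qquad U=V/|V| .$$
This is well defined, since $|V-u|\le\omega(1)\le1/2$ for small $\eta_0$. The map $U$ has bounded derivatives of all orders and equals $u$ at $r=0$. The derivatives of the mollifier in $r$ and $x$ have mean zero, so
$$|\partial_r^a\nabla^bU|\lesssim r^{-a-b}\omega(r)\quad(1\le a+b\le2),\qquad|\delta_hU|\lesssim\omega(|h|). \tag{8.3}$$

For a scalar test function $\phi$ and a constant vector $a$, (HWM) and (2.1) give
$$\langle\partial_tu,\phi a\rangle=\frac12\iint\delta_h\phi\;\delta_hu\cdot(a\times u)\,dx\,d\nu .$$
Take $\phi$ to be the mollifier at scale $r$, so that $\|\delta_h\phi\|_1\lesssim\min\{1,|h|/r\}$. By (8.2),
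$$|\partial_tU|\lesssim\min\{r^{-3/4},\,r^{-1/2}m(r)\}. \tag{8.4}$$

**Step 2: Construction of the frame.** We build a frame $E$ along $U$, with connection form $A$, in three stages.

At $(r,t)=(1,0)$ we use the Coulomb gauge. Let $F=U\cdot(\partial_1U\times\partial_2U)$. By (8.3) and the embedding $\dot H^{1/4}\subset L^{8/3}$,
$$\|F\|_{4/3}+\|F\|_\infty\lesssim1 .$$
The Biot–Savart kernel belongs to $L^1+L^4$. Hence $A_x=\frac1{2\pi}\frac{x^\perp}{|x|^2}*F$ satisfies $|A_x|\lesssim1$ and $\operatorname{curl}A_x=F$.

Since $\mathbb R^2$ is contractible, $U(1,0,\cdot)$ has some smooth frame. By (3.3), its connection form differs from $A_x$ by a gradient. A change of phase then gives a frame with connection form $A_x$. All derivatives of $F$ lie in $L^1\cap L^\infty$, so all derivatives of $A_x$ and of this frame are bounded.

Next we extend the frame in $t$ at $r=1$, and then in $r$ at every $t$, by parallel transport:
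$$\partial_tE=-(E\cdot\partial_tU)U\quad(r=1),\qquad\partial_rE=-(E\cdot\partial_rU)U .$$
These linear equations preserve the frame relations and the boundedness of all derivatives. By construction, $A_t=0$ at $r=1$ and $A_r=0$ everywhere. We set $e=E|_{r=0}$.

Integrating the curvature identity (3.3) in $t$, and using (8.3), (8.4) and $T\le1$, gives $|A_x|\lesssim1$ at $r=1$. Integrating it in $r$ gives
$$|A_x(r)|\lesssim1+\int_r^1\rho^{-3/2}d\rho\lesssim r^{-1/2},\qquad\big|A_t|_{r=0}\big|\lesssim\int_0^1m(r)^2\frac{dr}r\lesssim\mathcal B^2 .$$
The latter is the second bound in (4.7). The former, with (3.3) and (8.3), implies
$$|\nabla E|+|\partial_rE|\lesssim r^{-3/4}. \tag{8.5}$$
Thus $|\delta_he|\lesssim r^{1/4}+|h|r^{-3/4}$. Taking $r=|h|$ proves the first bound in (4.7) for $|h|\le1$. For $|h|>1$ it is trivial.

**Step 3: Estimate for $\mathcal N^R$.** Let $y=x+h$ and
$$\Theta(r)=\tfrac12E(r,x)\cdot\bar E(r,y)-1 .$$
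The kernel of $\mathcal N^R$ is $\Theta(0)=\Theta(1)-\int_0^1\partial_r\Theta\,dr$. The term $\Theta(1)$ contributes $-\frac12E\cdot[|D|,\bar E]\psi$, evaluated at $r=1$. This is bounded on $L^2$ by (2.5) and (8.5).

With $q=E\cdot\partial_rU$, the transport equation gives
$$\partial_r\Theta=G(x,y)\cdot\delta_hU(x),\qquad G(x,y)=\tfrac12\big(q(x)\bar E(y)-\bar q(y)E(x)\big).$$
By (8.3) and (8.5), $|G|\lesssim r^{-1}\omega(r)$ and $|\nabla_yG|\lesssim r^{-2}\omega(r)$. Put $a_j(x)=G(x,x)\cdot\partial_jU(x)$. Taylor's formula yields
$$|a_j|\lesssim\frac{\omega(r)^2}{r^2},\qquad|\partial_r\Theta-a_jh^j|\lesssim\frac{|h|^2\omega(r)^2}{r^3},\qquad|\partial_r\Theta|\lesssim\frac{\omega(r)\,\omega(|h|)}r .$$
For $|h|<r$ we use the first two bounds, treating $a_jh^j$ with the truncated Riesz transforms. For $|h|\ge r$ we use the third. Uniformly in $r'>0$, we obtain
$$\Big\|\int_{|h|>r'}\partial_r\Theta\;\psi(\cdot+h)\,d\nu\Big\|_2\lesssim\Big(\frac{\omega(r)^2}{r^2}+\frac{\omega(r)}r\int_{|h|\ge r}\omega(|h|)\,d\nu\Big)\|\psi\|_2\lesssim\frac{m(r)^2}r\|\psi\|_2,$$
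where the last step uses (8.1) and (8.2). Integrate in $r$, use (8.1), and let $r'\to0$. This proves the last bound in (4.7). $\square$

## 9. Solutions of the resonant equation and their approximation

### 9.1. Proof of Proposition 4.4

Introduce
$$y=x_1-\frac{1+2\mu}8\tau,\qquad\beta=\mu\Big(\frac\tau2+i\Big),$$
and define
$$\phi=\frac{\mathsf N}{\mathsf P},\qquad\mathsf N=y+\beta,\qquad\mathsf P=y^2+iy-\frac{|\beta|^2}{2\mu}.$$
The roots of $\mathsf P$ are $-\frac i2\pm\big(\frac{|\beta|^2}{2\mu}-\frac14\big)^{1/2}$. Since $\beta\ne0$, both lie in the open lower half-plane. Hence $\phi\in C^\infty(\mathbb R;H^\infty)$ and $\phi=\mathcal P_+\phi$.

**Step 1: Verification of (R).** Let
$$\mathsf L=i\big((\tfrac12+\mu)y+\beta\big),\qquad\mathsf M=\tfrac14\big((1+6\mu)y+(3+2\mu)\beta\big).$$
Using $\beta-\bar\beta=2i\mu$ and $\mathsf P-\bar{\mathsf P}=2iy$, one finds
$$|\mathsf N|^2=\mathsf L\bar{\mathsf P}+\bar{\mathsf L}\mathsf P,\qquad\mathsf N\bar{\mathsf L}=\mathsf M\bar{\mathsf P}+(2i\mu-\mathsf M)\mathsf P .$$
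These identities separate the poles in the two half-planes, and give
$$\mathcal P_+|\phi|^2=\frac{\mathsf L}{\mathsf P},\qquad\mathcal P_+(|\phi|^2\phi)=\frac{\mathsf N\mathsf L}{\mathsf P^2}+\frac{\mathsf M}{\mathsf P}.$$
When we substitute into (R), the terms with denominator $\mathsf P^3$ cancel. With primes denoting $y$-derivatives, the equation becomes
$$2(\mathsf P\,\partial_\tau\mathsf N-\mathsf N\,\partial_\tau\mathsf P)=\mathsf N\mathsf L'-\mathsf N'\mathsf L+\mathsf M\mathsf P'-\mathsf M'\mathsf P. \tag{9.1}$$
At fixed $x_1$ we have
$$\partial_\tau\mathsf N=\frac{2\mu-1}8,\qquad\partial_\tau\mathsf P=-\frac{1+2\mu}8(2y+i)-\frac{\mu\tau}4 .$$
Expanding, both sides of (9.1) equal
$$\frac{1+6\mu}4\,y^2+\frac{3+2\mu}2\,\beta y+\frac{1+6\mu}{8\mu}\,\beta^2 .$$

**Step 2: The norms.** At $\tau=-2\mu^{-1/2}$ we have $|\beta|\le\sqrt2$ and $|\beta|^2/(2\mu)=(1+\mu)/2$. The poles are then bounded and have imaginary part $-1/2$, so $\|\phi\|_{H^2}\lesssim1$.

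At $\tau=0$,
$$|\phi(0,0)|=2,\qquad|\phi(0,\mu)|=\frac{|1+i|}{|\mu-\frac12+i|}\le\sqrt2 .$$
The embedding $\dot H^s(\mathbb R)\subset\dot C^{s-1/2}(\mathbb R)$ now gives $\|\phi(0)\|_{\dot H^s}\gtrsim\mu^{1/2-s}$. $\square$

### 9.2. Proof of Proposition 4.5

Here constants may depend on $\Phi$ and $\tau_*$. All bounds are uniform for $0\le t\le\tau_*\varepsilon^{-2}$.

**Step 1: The approximate solution.** Let $\rho=(\varepsilon W)^{-1}$, which tends to $0$, and set
$$\Phi^\rho=1_{(\rho,\infty)}(D_1)\Phi,\qquad\Psi=-\tfrac14\mathcal P_-(|\Phi|^2\Phi).$$
Since $[0,\tau_*]$ is compact, $\Phi^\rho\to\Phi$ in $C^1([0,\tau_*];H^m)$ for every $m$. Define
$$\tilde z(t,x)=(\varepsilon\Phi^\rho+\varepsilon^3\Psi)(\varepsilon^2t,x_1+t,x_2),\qquad\tilde u=\big(\tilde z,\sqrt{1-|\tilde z|^2}\big).$$

The symbol of $\Lambda-|D_1|$ is at most $\min\{W^{-1}|\xi_2|,\,W^{-2}\xi_2^2/|\xi_1|\}$. The second bound gives
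$$\varepsilon\|(\Lambda-|D_1|)\Phi^\rho\|_2\lesssim\varepsilon W^{-2}\rho^{-1}=\varepsilon^3\rho=o(\varepsilon^3).$$
The first bound lets us replace $\Lambda$ by $|D_1|$ in all terms of size $\varepsilon^3$. Thus, up to errors that are $o(\varepsilon^3)$ in $L^2$,
$$\begin{aligned}\partial_t\tilde z&=\varepsilon\partial_1\Phi^\rho+\varepsilon^3(\partial_\tau\Phi+\partial_1\Psi),\\ i\Lambda\tilde z&=\varepsilon\partial_1\Phi^\rho-\varepsilon^3\partial_1\Psi,\\ i\big((\tilde u^3-1)\Lambda\tilde z-\tilde z\Lambda\tilde u^3\big)&=\varepsilon^3(\partial_\tau\Phi+2\partial_1\Psi).\end{aligned}$$
The last line uses (3.7) and (R).

By (3.6), the $\mathbb C$-component of the error $\mathcal E=\partial_t\tilde u-\tilde u\times\Lambda\tilde u$ is $o(\varepsilon^3)$ in $L^2$. Since $\mathcal E\cdot\tilde u=0$ and $\tilde u^3\ge1/2$, the same holds for its third component. Hence
$$\|\mathcal E\|_2=o(\varepsilon^3). \tag{9.2}$$

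**Step 2: Stability.** Let $u^\varepsilon$ be the smooth solution of (3.5) whose datum has $\mathbb C$-component $\varepsilon\zeta_0(\varepsilon x)\Phi(0,x)$ and positive third component. Then $u^\varepsilon(0)-Q\in C_c^\infty$. The difference $v=u^\varepsilon-\tilde u$ satisfies $\|v(0)\|_{H^4}=o(\varepsilon)$.

Suppose that $\|v\|_{H^3}\le\varepsilon$ on $[0,T]$, where $T\le\tau_*\varepsilon^{-2}$. Then $\|u^\varepsilon-Q\|_{H^3}\lesssim\varepsilon$ there. By (5.1) and Grönwall's inequality, $\|u^\varepsilon-Q\|_{H^4}\lesssim\varepsilon$, and so
$$\|v\|_{H^4}\lesssim\varepsilon\quad\text{on }[0,T]. \tag{9.3}$$

The difference solves $\partial_tv=\tilde u\times\Lambda v+v\times\Lambda u^\varepsilon-\mathcal E$. By (2.5) and (2.6),
$$\frac d{dt}\|v\|_2^2\lesssim\sum_{\{i,j,l\}=\{1,2,3\}}\|\nabla\tilde u^i\|_\infty\|v^j\|_2\|v^l\|_2+\|\mathcal E\|_2\|v\|_2 .$$
We have $\|\nabla\tilde z\|_\infty\lesssim\varepsilon$ and $\|\nabla\tilde u^3\|_\infty\lesssim\varepsilon^2$. Since both maps take values in the sphere,
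$$|v^3|=\tfrac12\big||u^\varepsilon-Q|^2-|\tilde u-Q|^2\big|\lesssim\varepsilon|v| .$$
So the sum is $O(\varepsilon^2\|v\|_2^2)$. Grönwall's inequality and (9.2) give $\|v\|_2=o(\varepsilon)$.

Interpolating with (9.3), we obtain $\|v\|_{H^3}=o(\varepsilon)$, which improves the assumption when $\varepsilon$ is small. By continuity and Lemma 5.1, the solution exists on $[0,\tau_*\varepsilon^{-2}]$ and obeys this bound throughout. Finally, $\tilde u$ differs from $Q+\varepsilon(\Phi(\varepsilon^2t,x_1+t,x_2),0)$ by $o(\varepsilon)$ in $H^3$. $\square$
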